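\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{Global well-posedness of the non-resistive 3D electron MHD equations near a uniform magnetic field via a normal mode method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a nonzero uniform magnetic field is globally stable for the electron MHD equations in $\R^3$, with no resistivity or other dissipation. Every small, smooth and localized perturbation gives a unique global solution, which decays at the optimal rate $t^{-1}$ and scatters to a linear whistler wave. No symmetry is assumed. We project Duhamel's formula onto the normal modes of the anisotropic linear operator and treat separately the strip of frequencies where its eigenvalues degenerate. The main new ingredients are an algebraic identity for the interaction of two modes and a weighted energy estimate in the strip that loses no derivative. For small data, this extends the local theory of Jeong and Oh to all times.
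\end{abstract}

\section{Introduction}

On scales shorter than the ion inertial length, the ions of a plasma barely move and the electrons carry the magnetic field. The typical oscillation in this regime is the whistler wave, which lightning excites along the field lines of the Earth \cite{St}. The same regime governs the magnetic field in the crust of a neutron star.

When resistivity is negligible, the standard model is the electron MHD system
\begin{equation}\label{emhd}
\rd_t\mathbf B+\curl\big((\curl\mathbf B)\times\mathbf B\big)=0,\qquad \dv\mathbf B=0
\end{equation}
in $\R^3$. Its nonlinearity is the Hall term of the Hall-MHD equations.

\subsection{Dispersion in place of dissipation}
The Hall term is quasilinear and of second order, and Sobolev energy estimates for \eqref{emhd} lose a derivative. Resistivity compensates for this loss, and the resistive Hall-MHD system is well understood for small data \cite{CDL,DT}. Without resistivity, Chae and Weng \cite{CW} ruled out global well-posedness of Hall-MHD in $H^m(\R^3)$. Jeong and Oh \cite{JO1} proved strong ill-posedness of \eqref{emhd} near degenerate fields, including $\mathbf B=0$, on domains with a periodic direction.

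A uniform background field removes this degeneracy. After a rotation and a rescaling we write $\mathbf B=e_3+b$ and obtain
\begin{equation}\label{eq}
\rd_tb+\rd_3\curl b=-\curl(J\times b),\qquad J=\curl b,\qquad \dv b=0 .
\end{equation}
The linear part has the dispersion relation $\pm\xi_3|\xi|$. The $L^2$ norm of $b$ is conserved, so any decay must come from dispersion.

\subsection{Stability problem for the uniform field}
Uniform fields are stable in ideal MHD \cite{BSS} and in viscous or damped non-resistive MHD \cite{LXZ,AZ,WWX,JKL}. We consider the corresponding question for \eqref{emhd}.

\begin{problem}\label{prob}
Does every sufficiently small, smooth and localized initial datum generate a global solution of \eqref{eq}? Does $\mathbf B(t)$ return to $e_3$ as $t\to\infty$?
\end{problem}

Besides the derivative loss, there are two obstacles. First, the eigenvalues vanish on the plane $\xi_3=0$. Frequencies near this plane stay near the $x_3$-axis and decay only at the non-integrable rate $t^{-1}$. Second, waves of different wavelengths can share a group velocity, and so they can interact for a long time.

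\subsection{Previous work}
To our knowledge, the best result on Problem~\ref{prob} is the local theory of \cite{JO2}. There $\ell^1_{\mathcal I}H^s$ is a Sobolev space with extra summability in $x_3$.

\begin{theorem}[I.-J. Jeong, S.-J. Oh]
Let $s>7/2$. Suppose that $\mathbf B_0$ is divergence-free and nowhere zero, that $\mathbf B_0-e_3\in\ell^1_{\mathcal I}H^s$, and that every nonconstant bicharacteristic of $(\mathbf B_0\cdot\xi)|\xi|$ escapes to $x_3=\pm\infty$. Then \eqref{emhd} has a unique local-in-time solution with datum $\mathbf B_0$.
\end{theorem}

\noindent The proof recovers the lost derivative by local smoothing along $x_3$, building on \cite{KPV,MMT}. We use the same mechanism, and also the $L^2$ identity of \cite{JO1} for the linearized equation.

Our scheme has parallels in the work of Jo, Kim and Lee \cite{JKL} on damped 2D MHD. They reduce the top-order energy estimate to a few key quantities. They then bound these by writing Duhamel's formula in the eigenmodes of the linear operator and cutting frequency space into strips according to the component along the background field. Their decay comes from the real parts of the eigenvalues, which vanish for \eqref{eq}. We replace it by vector fields \cite{Kl}, normal forms \cite{Sh} and the analysis of space-time resonances \cite{GMS,PS}. The idea of supplementing scaling and rotation by partial control of the remaining angular derivative is due to Guo, Pausader and Widmayer \cite{GPW}, for rotating fluids; see also \cite{RT}. Helical modes and their interaction coefficients are classical in turbulence theory \cite{Wa,GB}.

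\subsection{Summary of main result}
\begin{itemize}
\item \textbf{Stability without dissipation.} We answer both questions in Problem~\ref{prob} affirmatively, and we obtain the optimal decay rate and scattering.
\item \textbf{An identity for pairs of modes.} Suppose that two interacting modes $p,q$ have the same group velocity, and let $\xi=p+q$. We show that the squared frequency of the mode $\xi$ exceeds the square of the sum of their frequencies by exactly $(\xi_3^2+\frac14(\xi_1^2+\xi_2^2))^2$. The normal form therefore has an elliptic denominator; see Lemma~\ref{alg}.
\item \textbf{Control of the degenerate strip.} Near $\xi_3=0$ the interaction is critical, so no derivative may be lost. We find that $x_3b-(1+t)\curl b$ satisfies an equation with an exact cancellation in $H^{-1}$; see Proposition~\ref{strip}.
\end{itemize}

\subsection{Main result}
Throughout, $\tau=1+t$, $x_h=(x_1,x_2)$, $r=|x_h|$, $\br x=(1+|x|^2)^{1/2}$ and $U(t)=e^{-t\rd_3\curl}$.

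\begin{definition}
For $m\in\mathbb N$, the space $X^m$ is defined by the norm $\|h\|_{X^m}=\|h\|_{H^m}+\|\br x^mh\|_{L^2}$.
\end{definition}

\begin{maintheorem}\label{main}
There is an integer $m_0$ such that for each integer $m\ge m_0$ there are $\eps_0,C>0$ with the following property. If $\dv b_0=0$ and $\eps:=\|b_0\|_{X^m}\le\eps_0$, then \eqref{eq} has a unique global solution
$b\in C([0,\infty);X^{m-1})\cap L^\infty_{\rm loc}([0,\infty);X^m)$ with $b(0)=b_0$. It satisfies
\begin{equation}\label{decay}
\sum_{|\alpha|\le2}|\rd^\alpha b(t,x)|\le\frac{C\eps}{\tau\br{x/\tau}^{2}\br r^{1/4}},\qquad
\|b(t)\|_{H^{m-1}}+\tau^{-C\eps}\|b(t)\|_{H^m}\le C\eps .
\end{equation}
Moreover, $U(-t)b(t)$ converges in $H^{m-1}$ to a limit $b_\infty$, and $\|b(t)-U(t)b_\infty\|_{L^2}\le C\eps^2\tau^{-1/2}$.
\end{maintheorem}

\begin{remark}
The proof has three parts.
\begin{enumerate}
\item \emph{Reduction to key quantities.} The energy estimates need only a weighted pointwise bound on $b$. We pair it with an $L^4$ bound of size nearly $\tau^{-3/4}$.
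\item \emph{Mode analysis.} These two bounds reproduce themselves through Duhamel's formula up to an arbitrarily small power of $\tau$. Propositions~\ref{off}--\ref{gain} gain a fixed power.
\item \emph{Continuity.} The gain beats the loss, so the key quantities stay small.
\end{enumerate}
\end{remark}

\begin{remark}\label{rmk}
(i) The rate $\tau^{-1}$ is optimal. The proof gives $\|b(t)-U(t)b_0\|_{L^\infty}\le C\eps^2\tau^{-1}$. Hence $\|b(t)\|_{L^\infty}\ge c\eps\tau^{-1}$ when $b_0$ is a small multiple of a field as in Proposition~\ref{opt}.

(ii) Our $m_0$ is very large, and we have not tried to reduce it.
\end{remark}

\subsection{Organization of paper}
Section 2 contains the normal modes, the linear estimates, the local theory and the energy estimates. Theorem~\ref{main} is proved in Section 3. The oscillatory integral estimate is proved in the Appendix.

\section{Preliminaries}
We write $\|\cdot\|$ and $\br{\cdot,\cdot}$ for the norm and inner product of $L^2$, and $D=-i\nabla$. Implicit constants are independent of time and of the solution. Fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\lambda\in2^{\mathbb Z}$ and $\kappa>0$ set
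\[
P_\lambda=\chi(|D|/\lambda)-\chi(2|D|/\lambda),\qquad \chi_\kappa=\chi(D_3/\kappa).
\]
We put $h^\lambda=P_\lambda h$ for $\lambda\ge2$ and $h^1=\chi(|D|)h$. We also use the norms
\[
\|h\|_{X^j_\tau}=\|h\|_{H^j}+\|\br{x/\tau}^jh\|,\qquad \|h\|_{\mathcal B}=\sup_{\lambda\in2^{\mathbb Z}}(\lambda^{-1/4}+\lambda^3)\|P_\lambda h\|_{L^4}.
\]
Sobolev interpolation on unit cubes and H\"older's inequality give, for $i+|\alpha|\le j$,
\begin{equation}\label{intp}
\|\br{x/\tau}^i\rd^\alpha h\|\lesssim\|\br{x/\tau}^jh\|^{i/j}\,\|h\|_{H^j}^{|\alpha|/j}\,\|h\|^{1-(i+|\alpha|)/j}.
\end{equation}
If $\dv y=0$, then $\curl y\times y=\dv(y\otimes y-\frac12|y|^2I)$, so that
\begin{equation}\label{ibp}
\Big|\int z\cdot(\curl y\times y)\,dx\Big|\lesssim\int|\nabla z||y|^2dx .
\end{equation}

Let $O_\phi$ be the rotation by the angle $\phi$ about $e_3$. Equation \eqref{eq} is invariant under
\[
b\mapsto b_{\sigma,\phi}(t,x)=O_\phi^{-1}b(e^{2\sigma}t,e^\sigma O_\phi x).
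\]
The generators are $S=2t\rd_t+R$, where $R=x\cdot\nabla$, and $\Omega=x_1\rd_2-x_2\rd_1-e_3\times{}$. On scalars the last term of $\Omega$ is omitted. We write $Z^\alpha=S^{\alpha_1}\Omega^{\alpha_2}$.

The normal modes are given by the orthogonal projections
\[
\Pi_s(\xi)=\frac12\Big(I-\frac{\xi\otimes\xi}{|\xi|^2}+s\,\frac{i\xi\times}{|\xi|}\Big),\qquad s=\pm .
\]
Their sum is the Leray projection $\mathbb P$, and
\[
\curl\Pi_s=s|D|\Pi_s,\qquad U(t)\Pi_s=e^{-it\omega_s(D)}\Pi_s,\qquad \omega_s(\xi)=s\xi_3|\xi| .
\]
The group velocity is $v_s=\nabla\omega_s$, and we set
\[
\Gamma_s=x-tv_s(D)=e^{-it\omega_s(D)}\,x\,e^{it\omega_s(D)}.
\]

Consider two modes $(p,s)$ and $(q,s')$. Define
\begin{gather*}
\xi=p+q,\qquad a=s|p|,\qquad a'=s'|q|,\qquad d=a-a',\\
w=v_s(p)-v_{s'}(q),\qquad \Theta=\omega_s(p)+\omega_{s'}(q).
\end{gather*}
Let $T[\mathfrak n](u,u')$ be the bilinear operator obtained by inserting the symbol $\mathfrak n(p,q)$ in the Fourier representation of $u\times u'$. The polarization of $Q=J\times b$ is
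\[
Q(u,u')=\tfrac12(\curl u\times u'+\curl u'\times u).
\]
It equals $\frac12T[d](u,u')$ when $u=\Pi_su$ and $u'=\Pi_{s'}u'$. A factor $w_i$ gains a power of $t$:
\begin{equation}\label{wgain}
t\,T[w_i](u,u')=u\times\Gamma_{s',i}u'-\Gamma_{s,i}u\times u' .
\end{equation}
Let $\mathcal A$ be the algebra of finite sums of products $\mathfrak m(p)\mathfrak m'(q)$, with $\mathfrak m,\mathfrak m'$ smooth and homogeneous on $\R^3\setminus\{0\}$. We write $\equiv$ for equality modulo the ideal of $\mathcal A$ generated by $w_1,w_2,w_3$.

\begin{lemma}\label{alg}
Let $E(\xi)=(\xi_3^2+\frac14|\xi_h|^2)^2$. For all signs $s,s'$ there is $\mathfrak n_0\in\mathcal A$ such that
\begin{align}
d&\equiv\xi_3\,\mathfrak n_0,\label{id1}\\
d\,E(\xi)&\equiv d\,(\xi_3^2|\xi|^2-\Theta^2).\label{id2}
\end{align}
\end{lemma}
\begin{proof}
We have $v_s(p)=ae_3+p_3p/a$. Thus $|v_s(p)|^2=a^2+3p_3^2$ and $a\,v_{s,3}(p)=a^2+p_3^2$, and similarly for $q$. It follows that
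\[
v_{s,3}(p)\,d=(v_s(p)+v_{s'}(q))\cdot w-a'w_3-2(p_3-q_3)\xi_3 .
\]
Since $|v_{s,3}(p)|\ge|p|$, we may divide by $v_{s,3}(p)$, which proves \eqref{id1}.

For \eqref{id2}, set
\[
Y_1=\frac{3p_3^2}a-(2a'-a),\qquad Y_2=\frac{3q_3^2}{a'}-(2a-a'),\qquad Y_3=p\cdot q-3p_3q_3 .
\]
Direct computation gives $3w_3=Y_1-Y_2$ and
\begin{align*}
a'\,p\cdot w&=a'(2a-a')p_3-(p\cdot q)q_3=-a'p_3Y_2-q_3Y_3,\\
a\,q\cdot w&=a(a-2a')q_3+(p\cdot q)p_3=aq_3Y_1+p_3Y_3,\\
3\Big(\frac{p_3}a\,p+\frac{q_3}{a'}\,q\Big)\cdot w&=(2a-a')Y_1-(2a'-a)Y_2 .
\end{align*}
Since $Y_1\equiv Y_2$, the last line gives $dY_1\equiv dY_2\equiv0$. The first two lines then give $dp_3Y_3\equiv dq_3Y_3\equiv0$. Multiplying the identity
\[
3a=\frac{3p_3^2}a+\frac{6q_3^2}{a'}-Y_1-2Y_2
\]
by $dY_3/a$, we find $dY_3\equiv0$.

It therefore suffices to show that $\xi_3^2|\xi|^2-\Theta^2-E$ vanishes modulo $Y_1,Y_2,Y_3$. Put $\Sigma=a^2+a'^2$, $\rho=aa'$ and $z=p_3q_3$. Modulo $Y_1,Y_2,Y_3$ we have
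\begin{gather*}
|\xi|^2=\Sigma+6z,\qquad 3\xi_3^2=4\rho-\Sigma+6z,\qquad E=(\rho+3z)^2,\\
3\Theta^2=2\rho\Sigma-\Sigma^2+2\rho^2+6\rho z,\qquad 9z^2=\rho(5\rho-2\Sigma).
\end{gather*}
Hence $3(\xi_3^2|\xi|^2-\Theta^2-E)=9z^2-\rho(5\rho-2\Sigma)=0$.
\end{proof}

We turn to linear decay. For an absolute integer $n_0$, fixed in the Appendix, let
\[
N_0(g)=\sum_{j\le n_0}\|\Omega^jg\|,\quad N_1(g)=\sum_{i\le1,\,j\le n_0}\|R^i\Omega^jg\|,\quad N_2(g)=\sum_{i\le1,\,j\le n_0}\|\br xR^i\Omega^jg\| .
\]

\begin{lemma}\label{lin}
Let $0<\varsigma,\delta\le\frac1{12}$, let $k\ge6$, and set $\cN=N_0^{1/4}N_1^{1/4-\varsigma}N_2^{1/2+\varsigma}$. If $\dv g=0$ and $\tilde g=(1-\Delta)^kg$, then $u=U(t)\curl g$ satisfies
\[
\sum_{|\alpha|\le k}|\rd^\alpha u|\lesssim\frac{\br{x/\tau}^{-2}+\tau^{-\varsigma/2}}{\tau\br r^{1/4}}\,\cN(\tilde g),\qquad
\|u\|_{\mathcal B}\lesssim\tau^{-3/4+\delta}\cN(\tilde g).
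\]
\end{lemma}
\noindent The proof is in the Appendix. The next lemma says that waves outside the strip $|\xi_3|\le\kappa$ leave the axis.

\begin{lemma}\label{loc}
If $\hat h$ is supported in $|\xi_3|\ge\kappa$ and $t>0$, then
\[
\|\br r^{-1/4}e^{-it\omega_s(D)}h\|\lesssim(t\kappa)^{-1/16}\big(\|h\|_{H^1}+\|Rh\|\big).
\]
\end{lemma}
\begin{proof}
We may assume $t\kappa\ge1$. Let $r_0=(t\kappa)^{1/4}$, $\vartheta=(t\kappa)^{-1/2}$ and $u(t)=e^{-it\omega_s(D)}h$. The region $r\ge r_0$ contributes at most $r_0^{-1/4}\|h\|$. On $r\le r_0$ we decompose $\hat h$ by indicator functions of cones, which commute with $R$. By Bernstein's inequality in $x_h$, the cone $|\xi_h|\le\vartheta|\xi|$ contributes $O(r_0\vartheta\|h\|_{H^1})$.

On the rest we may assume by symmetry that $|\xi_1|\ge|\xi_2|$ and $\xi_1>0$. Then $\omega_s$ is monotone in $\xi_1$, and $|\rd_{\xi_1}\omega_s|=|\xi_1\xi_3|/|\xi|\gtrsim\kappa\vartheta$. Using $\omega_s$ as a variable in place of $\xi_1$ and applying Plancherel's theorem, we get
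\[
\sup_{x_1}\|u\|^2_{L^2_{t,x_2,x_3}}\lesssim(\kappa\vartheta)^{-1}\|h\|^2 .
\]
The same bound, with $Rh$ in place of $h$, holds for $Su=e^{-it\omega_s(D)}Rh$. Sobolev's inequality for $\sigma\mapsto u(e^{2\sigma}t,e^\sigma x)$ on $[0,1]$ now gives
\[
\|u(t)\|^2_{L^2(r\le r_0)}\lesssim\frac1t\int_t^{e^2t}\|(u,Su)(t')\|^2_{L^2(r\le er_0)}dt'\lesssim\frac{r_0}{t\kappa\vartheta}\big(\|h\|^2+\|Rh\|^2\big).\qedhere
\]
\end{proof}

\begin{proposition}\label{opt}
If $\varphi$ is a divergence-free Schwartz field and $\int\varphi\,dx_3$ is not identically zero, then $\|U(t)\varphi\|_{L^\infty}\ge c_\varphi\tau^{-1}$.
\end{proposition}
\begin{proof}
Choose Schwartz functions $\psi_1(x_h)$ and $\psi_2(x_3)$ with $\int\varphi\cdot\psi_1\,dx=1$, $\psi_2(0)=1$ and $\hat\psi_2\in C_c^\infty$. Let $\Psi=\psi_1(x_h)\psi_2(x_3/(L\tau))$. On the support of $\hat\Psi$, the symbol of $U(t)-I$ is $O(|\xi|/L)$. Thus $\br{U(t)\varphi,\Psi}=1+O(1/L)$, while $\|\Psi\|_{L^1}\lesssim L\tau$. It remains to fix $L$ large.
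\end{proof}

\subsection{Local well-posedness}
Set $\mu(t,x_3)=\tau/(\tau^2+x_3^2)$. Let $m\ge8$, and let $\eps_*=\eps_*(m)$ be the constant in Proposition~\ref{eng} below.

\begin{proposition}\label{lwp}
Suppose that $b(t_0)\in X^m$ is divergence-free and that $|b|+|\nabla b|\le\frac12\eps_*\mu$ at time $t_0$. Then \eqref{eq} has a unique solution in $C_tX^{m-1}\cap L^\infty_tX^m$ on an interval $[t_0,t_0+T]$. The length $T>0$ depends only on upper bounds for $t_0$ and $\|b(t_0)\|_{X^m}$.
\end{proposition}
\begin{proof}
Add $\eta\Delta b$, with $0<\eta\le1$, to the right-hand side of \eqref{eq}. The resistive Hall equation has a solution in $C_tH^m\cap L^2_tH^{m+1}$ that continues while its $H^m$ norm is bounded. This is \cite[Theorem 2.2 and the remark after its proof]{CDL}. The skew-adjoint operator $\rd_3\curl$ does not contribute to the energy estimates used there. The solution stays in $X^m$, because $\frac d{dt}\|\psi b\|^2\le C\|\psi b\|^2$ uniformly over bounded truncations $\psi$ of $\br x^m$, with $C$ depending on $\eta$ and $\|b\|_{L^\infty}$.

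While $|b|+|\nabla b|\le\eps_*\mu$, Proposition~\ref{eng} bounds $b$ in $X^m$, and hence $\rd_tb$ in $X^{m-2}$, uniformly in $\eta$. By \eqref{intp}, the pointwise bound then persists for a time independent of $\eta$. The embedding $X^m\subset X^{m-1}$ is compact, so we can let $\eta\to0$.

The difference $y$ of two solutions $b,b'$ satisfies
\begin{equation}\label{linz}
\rd_ty+\curl\big(\curl y\times(e_3+b')\big)+\curl(J\times y)=0 .
\end{equation}
The second term is orthogonal to $y$. By \eqref{ibp}, $\frac d{dt}\|y\|^2\lesssim\|\nabla J\|_{L^\infty}\|y\|^2$, which gives uniqueness.
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{eng}
There is $\eps_*(m)>0$ with the following property. Let $b\in L^\infty([t_0,T];X^m)$ solve \eqref{eq} with $\eta\Delta b$ added on the right, where $0\le\eta\le1$. Suppose that $|b|+|\nabla b|\le\eps_1\mu$ with $\eps_1\le\eps_*$. Then, uniformly in $\eta$,
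\[
\|b(t)\|_{H^m}\lesssim\tau^{C\eps_1}\|b(t_0)\|_{H^m},\qquad \|b(t)\|_{X^m_\tau}\lesssim\tau\|b(t_0)\|_{X^m}.
\]
\end{proposition}
\begin{proof}
The norm $\|b\|$ is nonincreasing. Put $\|h\|_\pm=\|\mu^{\pm1/2}h\|$ and $d_\lambda=\|b^\lambda\|_+$. Since $\mu(t,x_3-y_3)\lesssim\br{y_3}^2\mu(t,x_3)$, Bernstein's inequalities hold in these norms at frequencies $\lambda\ge1$, uniformly in $t$. In particular, $\|J^\lambda\|_+\sim\lambda d_\lambda$ for $\lambda\ge2$. For such $\lambda$ we have
\[
\rd_tb^\lambda+\rd_3J^\lambda+\curl(J^\lambda\times b)-\eta\Delta b^\lambda=\curl F_\lambda,\qquad F_\lambda=J^\lambda\times b-P_\lambda(J\times b).
\]
Decompose $J=\sum_\nu J^\nu$ in $F_\lambda$. For $\nu\ge\lambda/8$, use the kernel of $P_\lambda$ and the bound $|b(x-y)-b(x)|\lesssim\eps_1|y|\br y^2\mu(t,x_3)$. The sum of the remaining $J^\nu$ is $O(\eps_1\mu)$ and is annihilated by $P_\lambda$. It interacts only with the pieces of $b$ with index in $[\lambda/4,4\lambda]$. Hence
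\begin{equation}\label{comm}
\|F_\lambda\|_-\lesssim\eps_1\sum_{\nu\ge\lambda/8}\frac\nu\lambda\,d_\nu .
\end{equation}

Let $\psi=\arctan(x_3/\tau)$, so that $\rd_3\psi=\mu$ and $|\rd_t\psi|\le\tau^{-1}$. For small $\gamma>0$ define the symmetric operator
\[
H_\lambda h=\gamma\lambda^{-1}\big(\psi\curl h+\curl(\psi h)\big)=\gamma\lambda^{-1}(2\psi\curl h+\mu e_3\times h).
\]
Then $\mathcal E_\lambda=\br{(1-H_\lambda)b^\lambda,b^\lambda}\sim\|b^\lambda\|^2$. We compute $\frac12\mathcal E_\lambda'$. The resistive term is nonpositive, since $\|\nabla H_\lambda b^\lambda\|\lesssim\gamma\|\nabla b^\lambda\|$. The time derivative of $\psi$ contributes $O(\gamma\tau^{-1}\mathcal E_\lambda)$.

For the dispersive term, use $\curl(\mu e_3\times b^\lambda)=-\mu\rd_3b^\lambda-(\rd_3\mu)b^\lambda_h$, where $b^\lambda_h$ is the horizontal part. Its contribution is
\[
\br{\rd_3J^\lambda,H_\lambda b^\lambda}=-\frac\gamma\lambda\int\Big(\mu|J^\lambda|^2+\mu|\rd_3b^\lambda|^2-\frac12(\rd_3^2\mu)|b_h^\lambda|^2\Big)dx\le-c\gamma\lambda d_\lambda^2+C\gamma\tau^{-1}\mathcal E_\lambda .
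\]
The term $\curl(J^\lambda\times b)$ contributes
\[
\br{J^\lambda\times b,\curl H_\lambda b^\lambda}=\frac{2\gamma}\lambda\int\psi b\cdot(\curl J^\lambda\times J^\lambda)\,dx+O(\gamma\eps_1\lambda d_\lambda^2),
\]
which is $O(\gamma\eps_1\lambda d_\lambda^2)$ by \eqref{ibp}. Together with \eqref{comm}, these bounds give
\[
\mathcal E_\lambda'+c\gamma\lambda d_\lambda^2\le C\gamma\tau^{-1}\mathcal E_\lambda+C\eps_1\lambda d_\lambda\sum_{\nu\ge\lambda/8}\frac\nu\lambda\,d_\nu .
\]
Multiply by $\lambda^4\min(\lambda,\lambda_0)^{2m-4}$ and sum over $\lambda\ge2$. Take $\gamma$ to be a large multiple of $\eps_1$. By Schur's test the last term is absorbed on the left, up to $C\eps_1d_1^2\le C\eps_1\tau^{-1}\|b\|^2$. Gronwall's inequality and the limit $\lambda_0\to\infty$ prove the first estimate.

For the second, let $y=\|\br{x/\tau}^mb\|$ and test the equation with $\br{x/\tau}^{2m}b$. The weight decreases in time, and $(J\times(e_3+b))\cdot J=0$. Therefore \eqref{intp} gives
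\[
y'\lesssim\tau^{-1}\|\br{x/\tau}^{m-1}\nabla b\|\lesssim\tau^{-1}y^{1-1/m}\|b\|_{H^m}^{1/m}.
\]
Integration yields $y\lesssim(1+\log\tau)^m\tau^{C\eps_1}\|b(t_0)\|_{X^m}$, which suffices.
\end{proof}

\begin{proposition}\label{vf}
Let $n\ge2$, $k=3n$ and $m\ge4k$. If $b\in L^\infty([0,T];X^m)$ solves \eqref{eq} and $\|b\|_{W^{k,\infty}}\le\eps_1\tau^{-1}$, then
\[
\mathcal Z(t):=\sum_{|\alpha|\le n}\|Z^\alpha b(t)\|\lesssim\tau^{C\eps_1}\|b_0\|_{X^m}.
\]
\end{proposition}
\begin{proof}
Differentiate the equation for $b_{\sigma,\phi}$ in $(\sigma,\phi)$. We find that $y=Z^\alpha b$ is divergence-free and solves \eqref{linz} with $b'=b$ and a right-hand side $F_\alpha$. Here $F_\alpha$ is a linear combination of the terms $\curl(\curl Z^{\alpha'}b\times Z^{\alpha-\alpha'}b)$ with $0<\alpha'<\alpha$.

Let $j=|\alpha|$, $i=|\alpha'|$ and $I=[t'/2,t']\subset(0,T]$. For each $x$, apply the Gagliardo--Nirenberg inequality to $(\sigma,\phi)\mapsto h_{\sigma,\phi}(t',x)$ on $[-\frac12\log2,0]\times\mathbb S^1$. Raising it to the power $2j/i$ and integrating in $x$, we get, uniformly in $t'$,
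\[
\|Z^{\alpha'}h\|_{L^{2j/i}(I\times\R^3)}\lesssim\|h\|_{L^\infty(I\times\R^3)}^{1-i/j}\Big(\sum_{|\alpha''|\le j}\|Z^{\alpha''}h\|_{L^2(I\times\R^3)}\Big)^{i/j}.
\]
Take $h=b^\lambda$, for which $\|h\|_{L^\infty}\lesssim\lambda^{-k}\eps_1/(1+t')$. Commuting $Z$ with a frequency cutoff produces a cutoff of the same type. Since $k(1-i/j)\ge3$, we can apply two spatial derivatives and still sum in $\lambda$:
\[
\|Z^{\alpha'}b\|_{L^{2j/i}(I;W^{2,2j/i})}\lesssim\Big(\frac{\eps_1}{1+t'}\Big)^{1-i/j}\|\mathcal Z\|_{L^2(I)}^{i/j}.
\]
H\"older's inequality gives $\|F_\alpha\|_{L^2(I\times\R^3)}\lesssim\eps_1(1+t')^{-1}\|\mathcal Z\|_{L^2(I)}$. Insert this in the energy estimate for \eqref{linz} and sum over $t'=t,t/2,\dots$. We obtain
\[
\mathcal Z(t)^2\lesssim\mathcal Z(0)^2+\eps_1\int_0^t\frac{\mathcal Z(t')^2}{1+t'}\,dt',
\]
and Gronwall's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}: Global existence and scattering}
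We choose the parameters in the following order: $\delta>0$ is a small absolute constant, $n\ge(2n_0+1)/\delta$ is an integer, $k=3n$, and $m$ is large depending on these. The letter $C_0\ge1$ denotes absolute constants, \emph{independent of $\delta,n,k,m$}. We write $A\lessapprox B$ for $A\lesssim\tau^{C_0\delta}B$.

For a solution on $[0,T]$, the key quantities are collected in
\begin{equation}\label{G}
G=G(T)=\|b_0\|_{X^m}+\sup_{t\le T}\Big(\sum_{|\alpha|\le k}\big\|\tau\br{x/\tau}^2\br r^{1/4}\rd^\alpha b\big\|_{L^\infty}+\tau^{3/4-\delta}\|b\|_{\mathcal B}\Big).
\end{equation}
In the following propositions $G$ is assumed to be small, depending on $m$, and all times lie in $[0,T]$.

Let $f(t)=U(-t)\curl(-\Delta)^{-1}b(t)$ be the profile of the vector potential. Then $b=U(t)\curl f$, and Duhamel's formula reads
\begin{equation}\label{duh}
f(t)=f(0)+\sum_{L=1,2,4,\dots;\ L\le\tau}g_L,\qquad g_L=-\int_{L-1}^{\min(t,2L-1)}U(-t')\mathbb PQ(t')\,dt' .
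\end{equation}
A tilde denotes application of $(1-\Delta)^k$. Since $\dv b_0=0$, we have $\hat b_0(0)=0$. Thus, near $\xi=0$, the Fourier transform of $R^i\Omega^jf(0)$ is $O(\|b_0\|_{X^m})$ and its gradient is $O(\|b_0\|_{X^m}/|\xi|)$. It follows that
\begin{equation}\label{data}
N_2(\tilde f(0))\lesssim\|b_0\|_{X^m}.
\end{equation}

\begin{proposition}\label{bord}
We have
\begin{equation}\label{gL}
N_1(\tilde g_L)+L^{-1}N_2(\tilde g_L)+\sum_{j\le2n_0}\|\Omega^jg_L\|_{H^{4k}}\lesssim G^2L^{-1/2+C_0\delta}.
\end{equation}
Moreover, for $h\in\{f(t),\tilde f(t)\}$, $i\le1$ and $\kappa>0$,
\begin{equation}\label{fb}
N_1(h)\lesssim G,\qquad N_2(h)\lessapprox G\tau^{1/2},\qquad \|1_{|\xi_3|\le2\kappa}\widehat{R^ih}\|\lessapprox G\kappa^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
Proposition~\ref{eng} gives $\|b\|_{X^m_\tau}\lesssim G\tau$. Let $m'=m-2n-2$, and use the equation to convert time derivatives into spatial ones. For $|\alpha|\le n$, the $X^{m'}_\tau$ norms of $Z^\alpha b$ and $Z^\alpha Q$ are then $O(G\tau^{C(n)})$ and $O(G^2\tau^{C(n)})$, with an exponent $C(n)$ independent of $m$. If $m$ is large and $|\theta|\le2$, then \eqref{intp} yields the implication
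\begin{equation}\label{up}
\|h\|\lesssim A\tau^{\theta},\quad\|h\|_{X^{m'}_\tau}\lesssim A\tau^{C(n)}\quad\Longrightarrow\quad\|h\|_{X^{4k}_\tau}\lesssim A\tau^{\theta+\delta}.
\end{equation}

By Proposition~\ref{vf} and \eqref{up}, $\|Z^\alpha b\|_{H^3}\lesssim G\tau$, and so $\|Z^\alpha Q\|\lesssim G^2\tau^2$, for $|\alpha|\le n$. On the other hand, $\|Q\|\lesssim\|b\|_{\mathcal B}^2\le G^2\tau^{-3/2+2\delta}$. Interpolate between the $C^0$ and $C^n$ norms of the $L^2$-valued function $(\sigma,\phi)\mapsto Q_{\sigma,\phi}(t)$ on $[-1,0]\times\mathbb S^1$, and apply \eqref{up} again. This gives
\begin{equation}\label{Qb}
\|Z^\alpha Q\|_{X^{4k}_\tau}\lessapprox G^2\tau^{-3/2},\qquad|\alpha|\le2n_0+1 .
\end{equation}

Both $S$ and $\Omega$ commute with $U(-t)\mathbb P$. Writing $R=S-2t\rd_t$ and integrating by parts, we have
\[
R\int_{t_1}^{t_2}U(-t)\mathbb Ph\,dt=\int_{t_1}^{t_2}U(-t)\mathbb P(S+2)h\,dt-\Big[2t\,U(-t)\mathbb Ph\Big]_{t_1}^{t_2}.
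\]
Hardy's inequality in $\xi$ gives $\|\br xU(-t)\mathbb Ph\|\lesssim\|\br xh\|+t\|\nabla h\|$. These two facts and \eqref{Qb} prove \eqref{gL}, and also its version with $g_L$ in place of $\tilde g_L$.

For \eqref{fb}, sum over the $O(1+\log\tau)$ terms of \eqref{duh}. In the last bound, apply $\sup_{\xi_3}\|\hat h\|^2_{L^2_{\xi_h}}\lesssim\|h\|\|x_3h\|$ to each term.
\end{proof}

Estimate \eqref{gL} gives only $\cN(\tilde g_L)\lesssim G^2L^{\varsigma+C_0\delta}$, which just fails to be summable. We now gain a fixed power of $L$ in $N_0$.

For dyadic $\Lambda\ge2$ let $P^\Lambda=\sum_{1/\Lambda\le\lambda\le\Lambda}P_\lambda$. By \eqref{G},
\begin{equation}\label{cut}
\|b\|_{W^{1,4}}+\Lambda^{1/4}\|(1-P^\Lambda)b\|_{W^{1,4}}\lessapprox G\tau^{-3/4}.
\end{equation}
Below, $M_s$ denotes an operator $\mathfrak m(D)P^\Lambda\Pi_s$, where $\mathfrak m$ belongs to a fixed finite family of smooth homogeneous symbols arising from Lemma~\ref{alg}. Its symbol and the derivatives of order at most $5$ are $O(\Lambda^{C_0})$, and its kernel is $O(\Lambda^{C_0}\br x^{-5})$. Hence
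\begin{equation}\label{Mb}
|M_sb|+|M_s\chi_\kappa b|\lesssim\Lambda^{C_0}G\tau^{-1}\br r^{-1/4},\qquad\|M_sb\|_{L^4}\lessapprox\Lambda^{C_0}G\tau^{-3/4}.
\end{equation}

\begin{proposition}\label{off}
For $t\ge1$ and $\tau^{-3/4}\le\kappa\le1$,
\[
\|\br r^{-1/4}\Gamma_sM_s(1-\chi_\kappa)b\|\lessapprox\Lambda^{C_0}G\tau^{1/2-1/64}.
\]
\end{proposition}
\begin{proof}
We have $\Gamma_sM_s(1-\chi_\kappa)b=e^{-it\omega_s(D)}h$ with $h=xM_s(1-\chi_\kappa)\curl f$. The function $\hat h$ is supported in $|\xi_3|\ge\kappa$. The operator $\xi\cdot\nabla_\xi$ preserves the size of $\chi(\xi_3/\kappa)$. The operator $\nabla_\xi$ produces a factor $O(\kappa^{-1})$ supported in $|\xi_3|\le2\kappa$. So \eqref{fb} gives
\[
\|h\|_{H^1}+\|Rh\|\lessapprox\Lambda^{C_0}G(\tau^{1/2}+\kappa^{-1/2}).
\]
Since $t\kappa\gtrsim\tau^{1/4}$, the claim follows from Lemma~\ref{loc}.
\end{proof}

\begin{proposition}\label{strip}
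There is an absolute constant $c_1\in(0,\frac1{64}]$ such that, for $t\ge1$,
\[
\|\br r^{-1/4}\Gamma_sM_sb\|\lessapprox\Lambda^{C_0}G\tau^{1/2-c_1}.
\]
\end{proposition}
\begin{proof}
Set $\kappa=\tau^{-1/2}$, $b^\flat=\chi_\kappa b$ and $J^\flat=\curl b^\flat$. By Proposition~\ref{off}, it suffices to bound $\|\Gamma_sM_sb^\flat\|$.

\smallskip\noindent\emph{Step 1: exchange between the strip and its complement.} Let
\[
\mathcal R(u,u')=\chi_\kappa Q(u,u')-Q(\chi_\kappa u,\chi_\kappa u').
\]
We claim that
\begin{equation}\label{Rb}
\|\mathcal R(b,b)\|_{X^2_\tau}\lessapprox G^2\tau^{-3/2-c_1}.
\end{equation}
Since $\kappa^{-1}\le\tau$, the operator $\chi_\kappa$ is uniformly bounded on $X^j_\tau$. By \eqref{up}, it is enough to estimate the $L^2$ norm for $\tau\ge16$.

Put $\kappa'=\tau^{-3/4}$, $b'=\chi_{\kappa'}b$ and $b''=b-b'$. Then
\[
\mathcal R(b,b)=\mathcal R(b',b+b'')+\mathcal R(b'',b'').
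\]
Because $\chi_\kappa b'=b'$, the first term is a commutator. The inequality $\|[\chi_\kappa,g]h\|\lesssim\kappa^{-1}\|\rd_3g\|_{L^4}\|h\|_{L^4}$ shows that its norm is $\lessapprox(\kappa'/\kappa)G^2\tau^{-3/2}$.

In the second term we replace $b''$ by $P^\Lambda b''$ and bound the error by \eqref{cut}. Both remaining products have frequencies in $|\xi_3|\le4\kappa$. Their factors are combinations of $(1-\chi_{\kappa'})P^\Lambda b$ and $(1-\chi_\kappa)P^\Lambda b$. Split the factors into modes and insert \eqref{id1}. The term $\xi_3\mathfrak n_0$ gains a factor $\kappa$ and is estimated in $L^4\times L^4$. The terms containing $w_i$ are estimated by \eqref{wgain}, \eqref{Mb} and Proposition~\ref{off}. Altogether,
\[
\|\mathcal R(b,b)\|\lessapprox G^2\tau^{-3/2}\big(\tau^{-1/4}+\Lambda^{-1/4}+\Lambda^{C_0}\tau^{-1/64}\big)\qquad\text{for every }\Lambda .
\]
Taking $\Lambda\sim\tau^{1/(128C_0)}$, in this step only, proves \eqref{Rb} with $c_1=1/(512C_0)$.

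\smallskip\noindent\emph{Step 2: energy in the strip.} Let $K=x_3-\tau\curl$ and $W=\chi_\kappa Kb$. We have
\[
\curl(Kh)=K\curl h+e_3\times h,\qquad[\rd_t+\rd_3\curl,K]h=e_3\times\rd_3h .
\]
Since $x_3J^\flat\times b^\flat=J^\flat\times Kb^\flat$ and $\tau J^\flat\times b^\flat=-Kb^\flat\times b^\flat$, we also have
\begin{equation}\label{Kid}
K(J^\flat\times b^\flat)=J^\flat\times Kb^\flat+\curl(Kb^\flat\times b^\flat).
\end{equation}
Note that $Kb^\flat-W=[x_3,\chi_\kappa]b$. By \eqref{fb} and \eqref{Qb},
\begin{equation}\label{err}
\|Kb^\flat-W\|_{H^2}\lessapprox G\tau^{1/4},\quad\|\rd_3b^\flat\|\lessapprox G\tau^{-3/4},\quad\|[x_3,\chi_\kappa]\curl Q\|\lessapprox G^2\tau^{-1}.
\end{equation}
Apply $\chi_\kappa K$ to \eqref{eq} and write $\chi_\kappa Q=J^\flat\times b^\flat+\mathcal R(b,b)$. From \eqref{Rb}--\eqref{err} and $\|b^\flat\|_{W^{2,\infty}}\lesssim G/\tau$ we obtain
\begin{equation}\label{Weq}
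\rd_tW+\rd_3\curl W+\curl(J^\flat\times W)+\curl^2(W\times b^\flat)=(\rd_t\chi_\kappa)Kb+F,
\end{equation}
where $\|F\|\lessapprox G\tau^{-1/2-c_1}$.

We test \eqref{Weq} with $V=(1-\Delta)^{-1}W$, and set $y=\|W\|_{H^{-1}}=\|V\|_{H^1}$. The term $\rd_3\curl W$ drops out. The term with $\rd_t\chi_\kappa$ is nonpositive, because $\chi(\tau^{1/2}\xi_3)$ is nonnegative and nonincreasing in $t$. Since $\dv W=b^\flat_3$, we can write
\[
W=\curl^2V+V',\qquad V'=V-\nabla(1-\Delta)^{-1}b_3^\flat,\qquad\|V'\|_{H^1}\lesssim y+G .
\]
Applying \eqref{ibp} to the field $\curl V$ gives
\[
|\br{J^\flat\times W,\curl V}|\lesssim G\tau^{-1}y(y+G).
\]
The second-order term cancels because $(W\times b^\flat)\cdot W=0$:
\[
|\br{W\times b^\flat,\curl^2V}|=|\br{W,b^\flat\times V'}|\le y\,\|b^\flat\times V'\|_{H^1}\lesssim G\tau^{-1}y(y+G).
\]
Hence $y'\lesssim G\tau^{-1}y+G\tau^{-1/2-c_1+C_0\delta}$. As $G$ is small, Gronwall's inequality and \eqref{err} yield
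\begin{equation}\label{Kb}
\|Kb^\flat\|_{H^{-1}}\lessapprox G\tau^{1/2-c_1}.
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.} Let $h=M_s\chi_\kappa\curl f$, so that $\|\Gamma_{s,i}M_sb^\flat\|=\|x_ih\|$. Since $v_{s,3}=s|\xi|+s\xi_3^2/|\xi|$, we have
\[
\Gamma_{s,3}M_sb^\flat=M_sKb^\flat+\big([x_3,M_s]+M_s\curl-stD_3^2|D|^{-1}M_s\big)b^\flat .
\]
Thus $\|x_3h\|\lessapprox\Lambda^{C_0}G\tau^{1/2-c_1}$, by \eqref{Kb} and $t\kappa^2\le1$.

For the horizontal weight, suppose first that $8\Lambda\kappa\le1$. Then $|\xi_h|\gtrsim1/\Lambda$ on the support of $\hat h$, and
\[
|\xi_h||\nabla_{\xi_h}\hat h|\lesssim|\xi\cdot\nabla\hat h|+|\Omega\hat h|+|\hat h|+\kappa|\rd_{\xi_3}\hat h| .
\]
With \eqref{fb}, this gives the same bound for $\|x_hh\|$. If $8\Lambda\kappa>1$, the bound $\|xh\|\lessapprox\Lambda^{C_0}G\tau^{1/2}$ from \eqref{fb} already suffices after increasing $C_0$.
\end{proof}

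\begin{proposition}\label{gain}
There is an absolute constant $\beta\in(0,\frac12)$ such that $N_0(\tilde g_L)\lesssim G^2L^{-1/2-\beta+C_0\delta}$.
\end{proposition}
\begin{proof}
By \eqref{gL} we may assume $L\ge2$. Fix $\Lambda$ on the time interval defining $g_L$, and let $Q^\Lambda=Q(P^\Lambda b,P^\Lambda b)$. This is the divergence of a quadratic expression in $P^\Lambda b$, so \eqref{cut} gives
\[
\|Q-1_{|D|\ge1/\Lambda}Q^\Lambda\|\lessapprox\Lambda^{-1/4}G^2\tau^{-3/2}.
\]
Split the inputs of $1_{|D|\ge1/\Lambda}Q^\Lambda$ into modes $s,s'$, and project the output on a mode $s''$. Put $f_s=P^\Lambda\Pi_s\curl f$ and $\Phi=\omega_{s''}(\xi)-\Theta$. We must estimate
\[
1_{|\xi|\ge1/\Lambda}\iint e^{it\Phi}\,d\;\hat f_s(t,p)\times\hat f_{s'}(t,\xi-p)\,dp\,dt
\]
in $L^2_\xi$. By \eqref{id2}, there are $\mathfrak n_i\in\mathcal A$ such that
\[
d=\Phi\,\frac{d\,(\omega_{s''}(\xi)+\Theta)}{E(\xi)}+\sum_{i=1}^3\frac{w_i\mathfrak n_i}{E(\xi)} .
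\]
On $|\xi|\ge1/\Lambda$, the multipliers $1/E$ and $\omega_{s''}/E$ are $O(\Lambda^4)$. They depend only on $\xi$, so they can be taken out of the $L^2$ norm.

In the first term we integrate by parts in time. Since $\rd_t\curl f=-U(-t)\curl Q$, its contribution is bounded by a constant times
\[
\Lambda^{C_0}\Big(\sup_t\|b\|_{L^4}^2+\int\|Q\|\,\|b\|_{L^\infty}dt\Big)\lesssim\Lambda^{C_0}G^2L^{-3/2+C_0\delta}.
\]
By \eqref{wgain}, \eqref{Mb} and Proposition~\ref{strip}, the other terms contribute $O(\Lambda^{C_0}G^2L^{-1/2-c_1+C_0\delta})$. Therefore
\[
\|g_L\|\lesssim G^2L^{-1/2+C_0\delta}\big(\Lambda^{-1/4}+\Lambda^{C_0}L^{-c_1}\big).
\]
Choosing $\Lambda\sim L^{c_1/(2C_0)}$, we get $\|g_L\|\lesssim G^2L^{-1/2-2\beta+C_0\delta}$ with an absolute $\beta>0$. Finally,
\[
\|\Omega^j\tilde g_L\|^2\lesssim\|g_L\|\,\|\Omega^{2j}g_L\|_{H^{4k}},
\]
and \eqref{gL} completes the proof.
\end{proof}

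\subsection{Proof of Theorem~\ref{main}}
\begin{proof}[Proof of Theorem~\ref{main}]
Take $\varsigma=\beta/8$. Propositions~\ref{bord} and \ref{gain} give
\[
\cN(\tilde g_L)\lesssim G^2L^{-\beta/4+\varsigma+C_0\delta}\le G^2L^{-\beta/16},
\]
once $\delta$ is fixed with $C_0\delta\le\beta/16$. This choice is possible because $\beta$ and $C_0$ do not depend on $\delta$. Apply Lemma~\ref{lin} to each term of \eqref{duh}, and use \eqref{data}. We obtain
\[
\sum_{|\alpha|\le k}|\rd^\alpha b|\lesssim(\eps+G^2)\frac{\br{x/\tau}^{-2}+\tau^{-\varsigma/2}}{\tau\br r^{1/4}},\qquad\|b\|_{\mathcal B}\lesssim(\eps+G^2)\tau^{-3/4+\delta}.
\]
The first estimate controls the pointwise quantity in \eqref{G} where $\br{x/\tau}\le\tau^{\varsigma/4}$. Elsewhere, Proposition~\ref{eng} and \eqref{intp} give, for $m$ large,
\[
\sum_{|\alpha|\le k}|\rd^\alpha b|\lesssim\eps\tau\br{x/\tau}^{-(m-k-2)}\lesssim\eps\tau^{-2}\br{x/\tau}^{-3}.
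\]
This suffices, because $\br r\le\tau\br{x/\tau}$. We have shown that
\[
G(T)\le C_1\eps+C_1G(T)^2
\]
whenever $G(T)$ is small. The function $G$ is continuous, since $b\in C_tX^{m-1}$, and $G(0)\lesssim\eps$. Hence $G(T)\le2C_1\eps$ on the whole interval of existence, provided that $\eps_0$ is small. Propositions~\ref{eng} and \ref{lwp} then show that the solution is global. The pointwise and $H^m$ bounds in \eqref{decay} follow. Omitting $f(0)$ from \eqref{duh} gives the estimate in Remark~\ref{rmk}.

The increments of $U(-t)b(t)$ are the fields $\curl g_L$. They are $O(\eps^2L^{-1/2})$ in $L^2$ by Proposition~\ref{gain}, and $O(\eps L^{C\eps})$ in $H^m$. By interpolation they are $O(\eps L^{-1/(4m)})$ in $H^{m-1}$ when $\eps_0$ is small. Summing in $L$ proves the $H^{m-1}$ bound and the scattering statement.
\end{proof}

\section{Appendix}
\subsection{A planar oscillatory integral}
We use stationary phase with parameters and van der Corput's lemma; see \cite[Chapter VIII]{Ste}. Let $\zeta=\varrho(\sin\theta,\cos\theta)\in\R^2$ and $\omega(\zeta)=\pm\zeta_2|\zeta|$. Fix $\psi\in C_c^\infty((\frac14,3))$ equal to $1$ on $[\frac12,2]$. For $\nu\in\mathbb Z^2$ and $y\in\R^2$ set
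\[
I_\nu(t,y)=\int_0^{2\pi}\!\!\int e^{i(y\cdot\zeta-t\omega(\zeta)+\nu_1\varrho+\nu_2\theta)}\psi(\varrho)\,d\varrho\,d\theta .
\]

\begin{lemma}\label{osc}
There are $c,C>0$ such that, for $t\ge1$ and $|\nu|\le ct$,
\[
|I_\nu|\lesssim t^{-1}\br{y/t}^{-2}+I^*_\nu .
\]
Here $I_\nu^*$ is supported in $ct\le|y_1|\le|y|\le Ct$, and it satisfies $0\le I^*_\nu\le t^{-5/6}$ and $\|I^*_\nu\|_{L^4_y}\lesssim t^{-1/2}\log\tau$.
\end{lemma}
\begin{proof}
For $|y|\ge Ct$, integration by parts gives $O(|y|^{-3})$. For $|y|\le Ct$, use a partition of unity by small discs in $\zeta$. On each disc the phase divided by $t$ is a $C^\infty$-small perturbation of $y\cdot\zeta/t-\omega$. We have
\[
\det\nabla^2\omega=3\cos^2\theta-1 .
\]
Discs on which this determinant does not vanish contribute $O(t^{-1})$.

Consider a disc centred at a point $\zeta^0$ with $\cos^2\theta=\frac13$. Unless $y/t$ is close to $\nabla\omega(\zeta^0)$, the phase is nonstationary. As $\rd_1\omega(\zeta^0)\ne0$, we may thus assume $|y_1|\gtrsim t$. By homogeneity, $\nabla^2\omega(\zeta^0)\zeta^0=\nabla\omega(\zeta^0)\neq0$. So the Hessian has rank one and its kernel is not radial. In particular, the derivative of the determinant along the kernel is nonzero.

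Choose orthonormal coordinates $(z_1,z_2)$ with $\rd_{z_1}$ in the kernel, and let $(\eta_1,\eta_2)$ be the coordinates of $y/t$. Then $\rd_{z_2}^2\omega\ne0$ and $\rd_{z_1}^3\omega\ne0$ at $\zeta^0$. Up to $O(t^{-1})$, stationary phase in $z_2$ leaves
\[
t^{-1/2}\int e^{it(\eta_1z_1+\varphi(z_1))}A(z_1)\,dz_1,\qquad|\varphi'''|\sim1 .
\]
Here $A$ is uniformly smooth and $\varphi$ is independent of $\eta_1$. Let $z_*$ be the zero of $\varphi''$, and put $\ell=|\eta_1+\varphi'(z_*)|$. The last integral is $O(t^{-1/3})$ by the third derivative test. If $\ell\ge t^{-2/3}$, use the first derivative test where $|z_1-z_*|\ll\ell^{1/2}$ and the second derivative test elsewhere. This gives $O(t^{-1/2}\ell^{-1/4})$. The disc therefore contributes $O(\min(t^{-5/6},t^{-1}\ell^{-1/4}))$, which has the stated norms.
\end{proof}

\subsection{Proof of Lemma~\ref{lin}}
Suppose first that $h$ is scalar, with $\hat h$ supported in $\frac12\le|\xi|\le2$, and let $u=e^{-it\omega_s(D)}h$. We claim that
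\begin{equation}\label{unit}
|u|\lesssim\frac{\br{x/\tau}^{-2}+\tau^{-\varsigma/2}}{\tau\br r^{1/4}}\,\cN(h),\qquad\|u\|_{L^4}\lesssim\tau^{-3/4+\delta}\cN(h).
\end{equation}

In spherical coordinates write $\hat h=\sum_je^{ij\phi}h_j(\varrho,\theta)$. Stationary phase gives, for $z\ge0$,
\[
\int_0^{2\pi}e^{iz\cos\phi+ij\phi}d\phi=\sum_\pm e^{\pm iz}a_{j,\pm}(z),\qquad|a_{j,\pm}^{(l)}(z)|\lesssim\br j^{n_0-2}\br z^{-1/2-l}\quad(l\le3),
\]
for some absolute integer $n_0$. This fixes $n_0$. Up to factors of constant modulus, $u$ is the sum over $j$ and $\pm$ of the integrals
\[
\iint e^{i(y\cdot\zeta-t\omega(\zeta))}A\,d\varrho\,d\theta,\qquad y=(\pm r,x_3),\quad A=\varrho^2\sin\theta\;a_{j,\pm}(r\varrho\sin\theta)\,h_j(\varrho,\theta).
\]
The $\Omega$-derivatives in $N_i$ provide a summable factor $\br j^{-2}$, so we consider one such integral.

Extend $A$ by zero to $(\varrho,\theta)\in[0,2\pi]^2$; it vanishes at $\theta=0,\pi$. Let $\delta'=\delta/2$. We use the inequality $\br{r\sin\theta}^{-1/2}\le(\br r\sin\theta)^{-1/2+\delta'}$ and the Hardy inequality
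\[
\int_0^\pi|g|^2(\sin\theta)^{-1+2\delta'}d\theta\lesssim\int_0^\pi(|g|^2+|g'|^2)\sin\theta\,d\theta .
\]
They give, for $i=0,1$,
\[
\|\rd_\varrho^iA\|_{L^2_{\varrho,\theta}}\lesssim\br r^{-1/2+\delta'}N_i(h),\qquad\|\rd_\varrho^iA\|_{H^1_{\varrho,\theta}}\lesssim\br r^{-1/2+\delta'}N_2(h),
\]
and the same bounds hold for $r\rd_rA$. Expand $A=\psi(\varrho)\sum_\nu c_\nu(r)e^{i(\nu_1\varrho+\nu_2\theta)}$. By H\"older's inequality,
\begin{equation}\label{coef}
\|c_\nu\|_{\ell^1}\lesssim\big\|\br{\nu_1}^{3/4}\br\nu^{1/2+\varsigma}c_\nu\big\|_{\ell^2}\lesssim\br r^{-1/2+\delta'}\cN(h).
\end{equation}
Together with Bernstein's inequality, this proves \eqref{unit} for $t\le1$.

Let $t\ge1$. For the terms with $|\nu|>ct$, fix $\nu_1$ and sum in $\nu_2$ first. The integral in $\varrho$ is $O(\br{t\cos\theta}^{-1/2})$, by the second derivative test. The Cauchy--Schwarz inequality in $\theta$ and in $\nu_1$, with \eqref{coef}, then bounds these terms by a constant times
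\[
(\tau^{-1}\log\tau)^{1/2}\,\tau^{-1/2-\varsigma}\br r^{-1/2+\delta'}\cN(h).
\]
For $|\nu|\le ct$ we apply Lemma~\ref{osc}. Put $c_\nu^*=\sup_{ct\le r\le Ct}|c_\nu(r)|$. The bound on $r\rd_rA$ shows that $\sum_\nu c^*_\nu\lesssim t^{-1/2+\delta'}\cN(h)$. Our integral is thus bounded by a constant times
\[
\frac{\br{x/\tau}^{-2}+\tau^{-\varsigma/2}}{\tau\br r^{1/2-\delta'}}\,\cN(h)+\sum_{|\nu|\le ct}c^*_\nu\,I^*_\nu(t,\pm r,x_3).
\]
This gives the first bound in \eqref{unit}. By Minkowski's inequality it also gives the second one on any ball $|x|\le C'\tau$. Outside such a ball, the rapid decay of the frequency-localized kernel yields
\[
\|u\|_{L^2(|x|\ge C'\tau)}\lesssim\tau^{-1/2}\|\br x^{1/2}h\|\lesssim\tau^{-1/2}\cN(h).
\]
Interpolation with $\|u\|_{L^\infty}\lesssim\tau^{-1}\cN(h)$ completes the proof of \eqref{unit}.

Finally, let $h$ be a component of $(\rd^\alpha P_\lambda\Pi_s\curl g)(\cdot/\lambda)$. Scaling, with Hardy's inequality in $\xi$ for $N_2$, gives
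\[
\cN(h)\lesssim\lambda^{3+\varsigma+|\alpha|}\br\lambda^{-2k}\cN(\tilde g).
\]
Apply \eqref{unit} at $(\lambda^2t,\lambda x)$, and put $\tau'=1+\lambda^2t$. For $\lambda\le1$ we have $\tau'\ge\lambda^2\tau$, $\br{\lambda r}\ge\lambda\br r$ and
\[
\br{\lambda x/\tau'}^{-2}+\tau'^{-\varsigma/2}\lesssim\lambda^{-\varsigma}\big(\br{x/\tau}^{-2}+\tau^{-\varsigma/2}\big).
\]
So the pointwise and $L^4$ bounds for this piece carry a factor $\lambda^{3/4}$. For $\lambda\ge1$ we have $\tau\le\tau'\le\lambda^2\tau$, and they carry a factor $\lambda^{5+\varsigma+|\alpha|-2k}$. These factors are summable in $\lambda$, and for $\alpha=0$ they compensate for the weight in the norm of $\mathcal B$. \qed

\end{document}
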